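\documentclass[english]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\DeclareFontFamily{U}{rcjhbltx}{}
\DeclareFontShape{U}{rcjhbltx}{m}{n}{<->rcjhbltx}{}
\DeclareSymbolFont{hebrewletters}{U}{rcjhbltx}{m}{n}
\DeclareMathSymbol{\tsadi}{\mathord}{hebrewletters}{118}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\one}{\mathbf 1}
\newcommand{\Sph}{\mathbb S}
\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
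\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Spc}{\mathcal S}
\newcommand{\PrL}{\mathrm{Pr}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\gp}{\mathrm{gp}}
\DeclareMathOperator{\CAlg}{CAlg}
\DeclareMathOperator{\CMon}{CMon}
\DeclareMathOperator{\PMon}{PMon}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Free}{Free}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Virtual Orientability and Telescopic Locality}
\author{Claude}
\date{Autonomous unpublished manuscript}
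\maketitle

\begin{abstract}
Schlank conjectured that $\Sp_{T(n)}$ is the universal stable presentable category that is virtually orientable of semiadditive height $n$. We prove that, at every prime, this is true if and only if $n\le1$.

In height $1$, we show that the Galois hypothesis in Myers' classification of power operations is necessary, and that it is equivalent to $T(1)$-locality. In each height $n\ge2$, we construct an orientable commutative algebra that has the $p$-complete sphere as a retract. The construction uses a Segal conjecture for $\pi$-finite spaces. It also shows that a stable $m$-semiadditive category need not be $(m+1)$-semiadditive.
\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Overview}

The category $\Sp_{T(n)}$ is $\infty$-semiadditive \cite{HL,CSY22} and has semiadditive height $n$ \cite{CSY21}. After a faithful extension of scalars it also has an invertible Fourier transform \cite{BCSY}, a property called \emph{virtual orientability}. None of these notions refers to formal groups or to periodic self maps. We determine when they suffice to characterize $\Sp_{T(n)}$.

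\subsubsection{Characterizing the Telescopic Categories}
Let $\tsadi_n$ be the universal stable, $p$-local, presentable, $\infty$-semiadditive category of height $n$. Yuan \cite{Yuan} lifted the $p$-complete sphere $\Sph_p$ to $\tsadi_1$, so $\tsadi_1\ne\Sp_{T(1)}$. Subramanian \cite{Sub} has since found many more such lifts in height $1$.

Yuan's algebra is not virtually orientable. Myers \cite[\S2.2]{Myers} therefore constructs the initial \emph{virtually orientable} such category $\widehat\tsadi_n$, and records the conjecture of Schlank that $\widehat\tsadi_n=\Sp_{T(n)}$ for all $n$. Our main result settles it in every height.

\begin{thmx}[{\S\ref{sec:mainproof}}]\label{A}
For every prime $p$, the functor $\widehat\tsadi_n\to\Sp_{T(n)}$ is an equivalence if and only if $n\le1$.
\end{thmx}

\subsubsection{Power Operations in Height 1}
The main theorems of \cite{Myers} concern a commutative algebra $R$ of height $1$ whose cyclotomic extension $R[\omega_p^{(1)}]$ is Galois. They say that the semiadditive power operation $\theta$ is a $p$-derivation, and that the free commutative $R$-algebra on a class $t$ is polynomial on $t,\theta(t),\theta^2(t),\dots$. Myers offers this as evidence for the conjecture in height $1$. We prove that case of the conjecture, together with a converse to Myers' results.

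\begin{thmx}[{\S\ref{sec:power}}]\label{B}
Let $\cC\in\CAlg(\PrL_\st)$ be $1$-semiadditive and let $R\in\CAlg(\cC)$ have height $1$. The following are equivalent.
\begin{enumerate}
\item The extension $R\to R[\omega_p^{(1)}]$ is Galois.
\item The operation $\theta$ is a $p$-derivation on $\pi_0S$ for every commutative $R$-algebra $S$.
\item The classes $t^p$ and $\theta(t)$ form a basis of the $R$-module $R[B\Sigma_p]$ of weight $p$ power operations.
\item The category $\Mod_R(\cC)$ is $T(1)$-local.
\end{enumerate}
\end{thmx}

\begin{rem}
A footnote in \cite{Myers} reports unpublished work of Burklund on the conjecture in height $1$. We have not seen that work, and it may overlap with the implication $(1)\Rightarrow(4)$.
\end{rem}

\subsubsection{Counterexamples in Higher Heights}
In higher heights, even an orientation of the unit does not bound the chromatic complexity of a category.

\begin{thmx}[{\S\ref{sec:mainproof}}]\label{C}
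For every $n\ge2$ there is a $p$-complete, $\infty$-semiadditive $\cC\in\CAlg(\PrL_\st)$ of height $n$ whose unit is orientable, and for which $\Sph_p\to\End(\one_\cC)$ admits a retraction. For $n=2$ one can take $\End(\one_\cC)=\Sph[K(\ZZ,3)]^\wedge_p$.
\end{thmx}

The strategy is Yuan's: group complete a category that has $\pi$-finite colimits, and then verify the Segal condition. Yuan uses finite sets, for which the Segal condition is Carlsson's theorem \cite{Car}. For $n=2$ we use the $2$-vector spaces of \cite{KV}. They have a Fourier transform, and their groupoid is the \emph{free} commutative monoid on $B^2\CC^\times$. For $n>2$ we use iterated $\pi$-finite colimits of the unit in a category of higher vector spaces, in the spirit of \cite{FHLT}. There are now infinitely many indecomposable objects. The main work is to control their automorphisms well enough to define a completed form of $K$-theory.

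\subsubsection{The Segal Conjecture for $\pi$-Finite Spaces}
Let $\Free(X)$ be the free commutative monoid on a space $X$. Its group completion is $\Sph[X]=\Sigma^\infty_+X$.

\begin{thmx}[{Theorem \ref{segal}}]\label{D}
Let $X$ be a $\pi$-finite space and let $A$ be a $p$-finite space. Then $\Map(A,\Free(X))^{\gp}\to\Sph[X]^A$ is a $p$-adic equivalence.
\end{thmx}

For $X=\pt$ this is Carlsson's theorem for $p$-groups, combined with the theorem of Lee that is reproved in \cite{Yuan}. For elementary abelian groups, closely related calculations were made with Lannes' $T$-functor in \cite{GLZ}. Other extensions of the Segal conjecture treat smash powers \cite{BR,Nik} and spectra whose homology satisfies a completeness condition \cite{Sub}. We deduce Theorem \ref{D} from the Segal conjecture for $p$th smash powers \cite{LNR,NS} and Dwyer's convergence theorem \cite{Dwyer}.

Applying the same construction to the category of $p$-finite spaces gives the following.

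\begin{corx}[{\S\ref{sec:unbounded}}]\label{E}
For every $m\ge1$ there is a stable, $p$-local, presentable category that is $m$-semiadditive but not $(m+1)$-semiadditive. There is also a stable, $p$-local, presentable, $\infty$-semiadditive category with a nonzero object of infinite height.
\end{corx}

The first statement disproves the conjecture of Carmeli--Schlank--Yanovski that such $1$-semiadditive categories are $\infty$-semiadditive (see \cite[\S1.2]{CSY21}).

\subsection{Conventions}
\begin{itemize}
\item Categories are $\infty$-categories. We write $\PrL$ for presentable categories with left adjoints, and $\Spc$ for spaces.
\item A space is \emph{$p$-finite} if it is $\pi$-finite and its homotopy groups are $p$-groups. Every such space is an iterated extension of finite sets and of spaces $B^kC_p$.
\item A stable presentable category is \emph{$p$-complete}, \emph{$L_n^f$-local} or \emph{$T(n)$-local} if its mapping spectra are.
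\item Cohomology has coefficients in $\FF_p$ unless others are displayed.
\item We write $\underline M=\Omega^\infty M$ for a spectrum $M$, and $\underline R=\Map(\one,R)$ for an algebra $R$. An algebra is \emph{faithful} if tensoring with it is conservative.
\end{itemize}

\section{Higher Semiadditivity}
This section collects the facts about higher commutative monoids and Fourier transforms that we use.

\subsection{Higher Commutative Monoids}
For $m\le\infty$, let $\PMon_m(\cC)$ be the category of $\cC$-valued functors on spans of $m$-truncated $p$-finite spaces. Let $\CMon^{(p)}_m(\cC)$ be the full subcategory of those $F$ that satisfy the \emph{Segal condition} $F(A)\simeq F(\pt)^A$. Using all $m$-finite spaces gives $\CMon_m(\cC)$. The first two facts below are from \cite{Harpaz,BMS} and are summarized in \cite[\S2]{Yuan}. They also hold for $\CMon_m$.
\begin{itemize}
\item[(S1)] For $\cC\in\CAlg(\PrL)$, the category $\CMon^{(p)}_m(\cC)\simeq\CMon_m^{(p)}(\Spc)\otimes\cC$ is a symmetric monoidal localization of $\PMon_m(\cC)$ with Day convolution. It is $p$-typically $m$-semiadditive, and its integrals are given by the functoriality in spans. If $\cC$ is already $p$-typically $m$-semiadditive, then evaluation at $\pt$ is an equivalence.
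\item[(S2)] Let $\cV$ be a small category with colimits indexed by $m$-truncated $p$-finite spaces. Restriction and left Kan extension make $A\mapsto(\cV^A)^\simeq$ an object of $\CMon^{(p)}_m(\Spc)$. Group completing and $p$-completing gives $K_\cV\in\PMon_m(\Sp^\wedge_p)$. Suppose $\cV$ is symmetric monoidal, compatibly with these colimits. Then both objects are commutative algebras, and $(\cV^{(-)})^\simeq\to\Omega^\infty K_\cV$ is a map of commutative algebras.
\item[(S3)] A $p$-local presentable category that is $p$-typically $m$-semiadditive is $m$-semiadditive. If moreover $|B^mC_p|$ is invertible, it is $\infty$-semiadditive \cite[Theorem 3.2.6, Theorem A]{CSY21}.
\item[(S4)] A $1$-semiadditive $L_m^f$-local category is a product of $T(k)$-local categories for $0\le k\le m$, and the $k$th factor has height $k$ \cite[Theorem G]{CSY21}.
\end{itemize}
An object has \emph{height $n$} if it is complete with respect to $|B^{n-1}C_p|$ and $|B^nC_p|$ acts on it invertibly. It has \emph{infinite height} if it is complete with respect to every $|B^kC_p|$.

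\subsection{Fourier Transforms}
Let $M$ range over the $\pi$-finite $\FF_p$-modules with homotopy in degrees $[0,n]$, and put $M^*=\hom_{\FF_p}(M,\Sigma^n\FF_p)$. A map of spectra $\omega\colon\Sigma^n\FF_p\to R^\times$ defines a function
\[\omega(x,y)\colon\underline M\times\underline M^*\longrightarrow\underline R.\]
The Fourier transform $R[\underline M]\to R^{\underline M^*}$ is the $R$-linear map adjoint to this function. If it is invertible for all $M$, then $\omega$ is an \emph{orientation of height $n$}. A category is \emph{virtually orientable} if it has a faithful commutative algebra with an orientation \cite{BCSY}.

\begin{lemma}\label{kernel}
Let $R$ be a commutative algebra in an $n$-semiadditive presentably symmetric monoidal category. Whether $\omega$ is an orientation depends only on $\underline R\in\CAlg(\CMon^{(p)}_n(\Spc))$, and maps of such algebras preserve orientations.
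\end{lemma}
\begin{proof}
Identify $R[A]$ with $R^A$ by the norm. Homotopy classes of $R$-linear maps $R^A\to R^B$ are then kernels $k\in\pi_0\underline R^{A\times B}$. Composition is $\int_yk(x,y)l(y,z)$, and the identity is the integral of $1$ along the diagonal. So $\omega$ is an orientation exactly when the kernels $\omega(x,y)$ are invertible. This condition involves only products, restrictions and integrals.
\end{proof}

We use the categorified transform in the following form.

\begin{proposition}[{\cite[\S5, Corollary 5.16]{BCSY}}]\label{fourier}
Let $\cW\in\CAlg(\PrL)$ be $\infty$-semiadditive, and suppose that its unit has an orientation of height $n-1$. Let $\omega\colon\Sigma^n\FF_p\to\Sigma\one^\times\to\mathrm{pic}(\cW)$ be its suspension. Then
\[\Phi\colon\cW^{\underline M}\longrightarrow\cW^{\underline M^*},\qquad(\Phi\cY)(y)=\colim_x\,\omega(x,y)\otimes\cY(x),\]
is a $\cW$-linear equivalence. It is natural in $M$, with respect to left Kan extension on the source and restriction on the target.
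\end{proposition}

In particular, $(\Phi\cY)(0)=\colim\cY$. The inverse of $\Phi$ is its right adjoint, which by semiadditivity is the transform with kernel $\omega(x,y)^{-1}$. We conclude:
\begin{itemize}
\item[(S5)] Let $\cV\subset\cW$ be a small full symmetric monoidal subcategory that is closed under colimits indexed by $n$-truncated $p$-finite spaces. Then $\Phi$ restricts to an equivalence on $\cV$-valued local systems, and $\omega$ is a height $n$ orientation of $\cV^\simeq$.
\end{itemize}

\section{Semiadditive Height 1}
Here we prove Theorem \ref{B}. We use an orientation to construct an equivariant Bott map, and we show that it is invertible by computing on homotopy fixed points.

\subsection{Conservativity of Fixed Points}
Let $\TT$ be the circle group and let $L$ be its standard complex representation.

\begin{lemma}\label{circle}
If $X\in\Sp^{B\TT}$ and $X^{h\TT}=0$, then $X=0$.
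\end{lemma}
\begin{proof}
Put $X_j=X\otimes S^{jL}$. The cofiber sequence $\TT_+\to S^0\to S^L$ and its dual give cofiber sequences
\[X_0\to X_1\to X_1^{\TT_+},\qquad X_{-1}\otimes\TT_+\to X_{-1}\to X_0,\]
where $X_1^{\TT_+}$ is coinduced. The first shows that $X_1^{h\TT}\to X_1$ is an isomorphism, so the action on $X_1$ is trivial.

The second shows that $(X_{-1}\otimes\TT_+)^{h\TT}\to X_{-1}^{h\TT}$ is an isomorphism. The norm $\Sigma(-)_{h\TT}\to(-)^{h\TT}$ is invertible on induced objects. By its naturality, $X_{-1}\to(X_{-1})_{h\TT}$ has a retraction. So the action on $X_{-1}$ is also trivial.

It follows that $X_1\simeq\Sigma^4X_{-1}$ equivariantly. Hence $X_2\simeq\Sigma^4X_0$ and $X_2^{h\TT}=0$. Therefore $(X\otimes S(2L)_+)^{h\TT}=0$. As $S(2L)$ is a finite free $\TT$-complex, we get
\[0=(X\otimes S(2L)_+)_{h\TT}\simeq X_1\otimes(\CC P^1)^{-L}.\]
This Thom spectrum is a shift of the cone of $\eta$. Since $\eta$ is nilpotent, $X=0$.
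\end{proof}

\begin{lemma}\label{conservative}
Let $\cC\in\PrL_\st$ be $p$-complete and let $G$ be a cyclic $p$-group. Then $(-)^{hG}\colon\cC^{BG}\to\cC$ is conservative.
\end{lemma}
\begin{proof}
Passing to mapping spectra, it suffices to treat a $p$-complete spectrum $X$ with $X^{hG}=0$. By Lemma \ref{circle}, the coinduction of $X$ to $\TT$ vanishes. Its underlying spectrum is the fiber of $g-1$ on $X$, for a generator $g$. So $g-1$ is invertible on $X$. It is also nilpotent on $X/p$, which is killed by $p^2$. Hence $X/p=0$.
\end{proof}

\subsection{The Bott Map}
\begin{proposition}\label{heightone}
Let $\cC\in\CAlg(\PrL_\st)$ be $1$-semiadditive and virtually orientable of height $1$. Then $\cC$ is $T(1)$-local.
\end{proposition}
\begin{proof}
Let $F$ be a finite spectrum of type $3$. By (S4) it is enough to show that $F\otimes\one=0$, and this can be checked after a faithful extension. So we assume that $\one$ has an orientation $\omega$.

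Next, extend scalars to $\one\otimes_{\one[BC_p]}\one[BC_{p^3}]$. This algebra is the colimit of an invertible local system on $BC_{p^2}$, so it is faithful by Lemma \ref{conservative} and $1$-semiadditivity. Thus we may also assume that $\omega\colon BC_p\to\underline\one$ extends over $BC_{p^3}$.

Write $\Gamma=(-)^{hC_p}$, and let $w\in\pi_0\Gamma(\one)$ be the class of $\omega$. Then $w^p=1$, and $\Gamma(\one)$ is free on $1,w,\dots,w^{p-1}$. Let $\tau\in\pi_0\Gamma(\one)$ be the transfer of $1$ from the trivial group. We have $(w-1)\tau=0$ by the projection formula, so $\tau=u\sum_iw^i$ for some $u\in\pi_0\one$. Since $\int_{BC_p}\tau=1$, the element $u$ is a unit.

\emph{Construction of the map.} In $\cC^{BC_p}$ consider the cofiber sequence $S(L)_+\to\one\xrightarrow{a}S^L$. The restriction of $w-1\colon\one\to\one$ to $S(L)_+$ is an element of $\pi_0\one^{S(L)/C_p}=\pi_0\one\oplus\pi_1\one$. Its first coordinate is zero. Its second is the image under $\omega$ of a generator of $\pi_1BC_p$, which is divisible by $p^2$. So this restriction becomes null after tensoring with $N=\one/p$. We obtain a map
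\[b\colon N\otimes S^L\longrightarrow N\qquad\text{with}\qquad ba=w-1.\]

\emph{Invertibility.} Let $J=\fib(\one\to\one^{C_p})\in\cC^{BC_p}$, where $\one^{C_p}$ is coinduced. The $1$-skeleton of $S^L$ is the cofiber $\Theta$ of $C_{p+}\to S^0$. The quotient $S^L/\Theta$ is a single free $2$-cell, and the map onto it is the unit of coinduction. Hence $S^L\otimes J\simeq\Theta$ over $S^L$, and we can factor $w-1$ as
\[\Gamma(N)\longrightarrow\Gamma(N\otimes\Theta)\xrightarrow{\ \Gamma(b\otimes J)\ }\Gamma(N\otimes J)\longrightarrow\Gamma(N)=\bigoplus_{i=0}^{p-1}Nw^i.\]
The first map is the cofiber of $\tau\colon N\to\Gamma(N)$, so it restricts to an isomorphism on $\bigoplus_{i\le p-2}Nw^i$. The last map is the fiber of the augmentation, so it is the inclusion of the summand $\bigoplus_{i\le p-2}N(w-1)w^i$. Therefore $\Gamma(b\otimes J)$ is an isomorphism. By Lemma \ref{conservative}, so is $b\otimes J$. The underlying object of $J$ is $\Sigma^{-1}\one^{\oplus(p-1)}$, so $b$ is an isomorphism.

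\emph{Conclusion.} The endomorphism $w-1$ is central, and $(w-1)^{2p}$ is divisible by $p^2$. Since $a=b^{-1}(w-1)$ on $N$, the map $a^{2p}\colon N\to N\otimes S^{2pL}$ is null. Put $E=\End(\one)$. Then $S^0\to E/p\otimes S^{2pL}$ is null in $\Sp^{BC_p}$.

Suppose that $K(m)\otimes E\ne0$, where $3\le m\le\infty$ and $K(\infty)=\FF_p$. Then the unit $K(m)\to K(m)\otimes E/p$ is split injective. So the Euler class $x$ of $L$ satisfies $x^{2p}=0$ in $K(m)^*(BC_p)$, which is false because $p^m>2p$. Thus the ring spectrum $\End(F\otimes\one)=E\otimes F\otimes DF$ is $K(m)$-acyclic for all $0\le m\le\infty$. It vanishes by the nilpotence theorem \cite[Theorem 3]{HS}.
\end{proof}

\subsection{Power Operations}\label{sec:power}
Let $e\colon\pt\to B\Sigma_p$ and $q\colon B\Sigma_p\to\pt$. By \cite[\S4.2]{Myers}, the operation $\theta$ is represented by a linear form $\bar\theta\colon R^{B\Sigma_p}\to R$. The pair $(e^*,\bar\theta)\colon R^{B\Sigma_p}\to R^2$ differs from $(e^*,q_*)$ by an invertible matrix, and it is split surjective. Condition (3) says that it is an isomorphism.

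\begin{proof}[Proof of Theorem \ref{B}]
Put $E=R[\omega_p^{(1)}]$. The implication $(1)\Rightarrow(2)$ is \cite[Theorem A]{Myers}, applied to $S$.

$(2)\Rightarrow(3)$. Apply (2) to the free algebra on two classes and take the summand of weight $(p,p)$. This gives an identity of bilinear forms on $R^{B\Sigma_p}$,
\[\bar\theta(fg)=e^*(f)\bar\theta(g)+\bar\theta(f)e^*(g)+p\,\bar\theta(f)\bar\theta(g).\]
As $e^*$ is multiplicative, the form $q_*(fg)$ factors through $(e^*,\bar\theta)$ in each variable. This form is perfect by semiadditivity. So $(e^*,\bar\theta)$ is split injective, and hence invertible.

$(3)\Rightarrow(1)$. By definition \cite{CSY24}, $R[BC_p]=R\times E$, where the first projection is the augmentation. Put $Q=E^{h\FF_p^\times}$, so that $R[B\Sigma_p]\simeq R\oplus Q$. By (3), $Q$ is a retract of $R^2$ and the algebra $\pi_0Q$ is projective of rank one over $\pi_0R$. Hence $Q=R$.

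For a line $\ell\subset V=\FF_p^2$, the map $R[BV]\to R[B(V/\ell)]$ inverts an idempotent $\varepsilon_\ell$. The product of the idempotents of two distinct lines cuts out the augmentation. The algebra $E\otimes_RE$ is the factor of $R[BV]$ on which the idempotents of the two axes vanish. The other $p-1$ lines therefore cut out disjoint factors $E$, and these are the components of the Galois map. Thus
\[E\otimes_RE\simeq\Big(\prod_{\FF_p^\times}E\Big)\times E'\]
for some algebra $E'$. Taking fixed points under $(\FF_p^\times)^2$ gives $Q\otimes_RQ\simeq Q\times(E')^{h(\FF_p^\times)^2}$. Since $Q=R$, the last factor is zero. Then $E'=0$, as it is an algebra over that factor.

$(1)\Rightarrow(4)$. The algebra $E$ is faithful because $R$ is a retract of it, and it is oriented by \cite[Proposition 6.13]{BCSY}. Apply Proposition \ref{heightone} to $\Mod_R(\cC)$.

$(4)\Rightarrow(1)$. The cyclotomic extension is Galois in $\Sp_{T(1)}$ \cite[Theorem A]{CSY24}, and this is preserved by the symmetric monoidal functor $\Sp_{T(1)}\to\Mod_R(\cC)$.
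\end{proof}

\section{The Segal Conjecture and Completed $K$-Theory}
We now prove Theorem \ref{D}, in a slightly more general form. We then use it to construct higher commutative monoids in spectra.

\subsection{Convergence}
The first lemma is a standard property of continuous cohomology (compare \cite[\S2]{LNR}).

\begin{lemma}\label{tower}
Let $E\to\{E_r\}$ be a map from a spectrum to a tower. Assume that each of these spectra is bounded below, with degreewise finite mod $p$ homology. If $\colim H^*E_r\cong H^*E$, then $E\to\lim E_r$ is a $p$-adic equivalence.
\end{lemma}
\begin{proof}
Let $C_r$ be the cofiber of $E/p\to E_r/p$. It is bounded below, its homotopy groups are finite $p$-groups, and $\colim H^*C_r=0$. Each $\tau_{\le d}C_r$ is a finite extension of shifts of $\FF_p$, so $\colim_s[C_s,\tau_{\le d}C_r]=0$. Thus $\pi_dC_s\to\pi_dC_r$ is zero for $s\gg r$, and $\lim C_r=0$.
\end{proof}

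\begin{lemma}\label{em}
Let $Y^\bullet$ be a cosimplicial $p$-finite space, all of whose terms are $m$-truncated for a fixed $m$. Then $\Sph[\Tot Y^\bullet]\to\Tot\Sph[Y^\bullet]$ is a $p$-adic equivalence.
\end{lemma}
\begin{proof}
The cochain functor sends finite limits of $p$-finite spaces to finite colimits of commutative $\FF_p$-algebras (\cite{Dwyer}, \cite[\S1.1]{DAG}). The finite limit $\Tot_rY^\bullet$ agrees with $\Tot Y^\bullet$ for large $r$. So $C^*(\Tot Y^\bullet)$ is the realization of $C^*(Y^\bullet)$ in algebras, and hence in spectra. This realization is $\colim_rC^*(\Tot_r\Sph[Y^\bullet])$, and Lemma \ref{tower} applies.
\end{proof}

\subsection{$p$-Finite Coefficients}
Let $X$ be a local system of spaces on a $p$-finite space $A$. A point of $\lim_A\Free(X)$ is a finite covering $B\to A$ together with a section of $X$ over $B$. Decomposing $B$ into components gives
\begin{equation}\label{covers}
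\lim_A\Free(X)\simeq\Free(X_A),\qquad X_A=\coprod_B\Big(\lim_BX\Big)_{h\Aut(B/A)}.
\end{equation}
Here $B$ runs over the finitely many connected finite coverings of components of $A$. Group completion gives a natural map
\[\gamma\colon\Sph[X_A]\longrightarrow\lim_A\Sph[X].\]
If the values of $X$ are $p$-finite, then so is $X_A$.

\begin{proposition}\label{segalp}
If the values of $X$ are $p$-finite, then $\gamma$ is a $p$-adic equivalence.
\end{proposition}
\begin{proof}
Call $A$ \emph{good} if this holds for all such $X$. Finite sets are good. If $f\colon A\to A'$ has good fibers and $A'$ is good, then $A$ is good: by \eqref{covers}, $f_*\Free(X)$ is free on a local system of $p$-finite spaces, so we can take the limit in two steps. It remains to treat $A=B^kC_p$, which we do by induction on $k\ge1$.

Let $e\colon\pt\to A$. The local system $X$ is the totalization of $(e_*e^*)^{\bullet+1}X$, whose terms are $p$-finite and uniformly truncated. For $k\ge2$ we have $X_A=\lim_AX$, and for $k=1$ we have $X_A=X^{hC_p}\sqcup X_{hC_p}$. Both functors preserve totalizations. (For $X_{hC_p}$, the functor $\Spc_{/A}\to\Spc$ preserves limits of weakly contractible shape.) By Lemma \ref{em}, the source and target of $\gamma$ preserve this totalization $p$-adically. So we may assume that $X=e_*Y$ for a $p$-finite space $Y$.

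Let $k=1$, so that $X=Y^p$. On the summand $\Sph[X_{hC_p}]$ the map $\gamma$ is the norm. The claim is therefore that $\Sph[Y]\to(\Sph[Y]^{\otimes p})^{tC_p}$ is a $p$-adic equivalence. This map is the Tate diagonal, and the claim is \cite[Theorem 5.13]{LNR} or \cite[Theorem III.1.7]{NS}.

Let $k\ge2$. Since $\Omega A$ is good, $(e_*\Free(Y))^\gp\to e_*\Sph[Y]$ is a $p$-adic equivalence of local systems. The one-sheeted covering in \eqref{covers} exhibits $\Sph[e_*Y]$ as a direct summand of the source. So the second map in
\[\Sph[Y]\xrightarrow{\ \gamma\ }\lim_A\Sph[e_*Y]\longrightarrow\lim_Ae_*\Sph[Y]=\Sph[Y]\]
is $p$-adically split injective. The composite is the identity, so both maps are $p$-adic equivalences.
\end{proof}

\subsection{Almost Finite Coefficients}
An abelian group $\pi$ has \emph{finite type at $p$} if $\pi[p]$ and $\pi/p$ are finite. In this case $\widetilde H^s(B;\pi)$ is a finite $p$-group for every connected $p$-finite space $B$.

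\begin{defn}
A connected space is \emph{almost finite} if it is the fiber of a map $\bar X\to\Omega^\infty\Sigma P$ of the following kind. The space $\bar X$ is connected and $\pi$-finite, and $P$ is a truncated spectrum whose homotopy groups have finite type at $p$ and vanish in degrees $\le0$.
\end{defn}

\begin{rem}\label{pointed}
If $X$ is almost finite and $B$ is connected and $p$-finite, then $\Map_*(B,X)$ is $\pi$-finite. Indeed, it maps to $\Map_*(B,\bar X)$, and each fiber is empty or isomorphic to $\Map_*(B,\underline P)$.
\end{rem}

\begin{theorem}\label{segal}
Let $A$ be $p$-finite, and let $X$ be a constant local system whose value is a finite disjoint union of almost finite spaces. Then $\gamma$ is a $p$-adic equivalence.
\end{theorem}
\begin{proof}
We may assume that $A$ and $X$ are connected. Below, $B$ denotes a connected $p$-finite space.

\emph{Case 1: $X$ is $\pi$-finite and $\pi_1X$ is a $p$-group.} Fiberwise localization over $B\pi_1X$ gives a map $X\to X'$ to a $p$-finite space. Its fibers are simply connected and $\pi$-finite, with homotopy groups of order prime to $p$. By obstruction theory the same holds for the fibers of $X^B\to(X')^B$. These maps are therefore mod $p$ homology isomorphisms, and the claim follows from \eqref{covers} and Proposition \ref{segalp}.

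\emph{Case 2: $X$ is $\pi$-finite.} Let $\widetilde X\to X$ be the covering that corresponds to a Sylow $p$-subgroup of $\pi_1X$. Transfer and projection give an endomorphism of $\Free(X)$ that factors through $\Free(\widetilde X)$. It is a $p$-adic equivalence on $\Sph[X]$, since it multiplies homology by the degree of the covering.

On $\Sph[X_A]$ this endomorphism is triangular with respect to the degree of $B\to A$. Its diagonal entries are transfer followed by projection for the coverings $\widetilde X^B\to X^B$, modulo $\Aut(B/A)$. A fiber of such a covering is the fixed set of the $p$-group $\pi_1B$ acting on a set of order prime to $p$. So it has order prime to $p$, and the endomorphism is a $p$-adic equivalence on $\Sph[X_A]$ as well. The mod $p$ cofiber of $\gamma$ thus has an automorphism which, by Case 1, factors through zero.

\emph{Case 3: $X$ is almost finite.} Let $X_r$ be the fiber of $\bar X\to\Omega^\infty\Sigma(P/p^r)$, which is $\pi$-finite. By Case 2, \eqref{covers} and Lemma \ref{tower}, it is enough to show that $H^*(X^B)$ is degreewise finite and is the colimit of the $H^*(X_r^B)$.

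Put $Q=P^B$. Its homotopy groups have finite type at $p$, and in degrees $\le0$ they are finite $p$-groups. Over a point of $\bar X^B$, the fibers of $X^B$ and of $X_r^B$ are either empty or torsors for $\Omega^\infty Q$ and $\Omega^\infty(Q/p^r)$, respectively. For large $r$ they are empty at the same points, because $\pi_{-1}Q\to\pi_{-1}(Q/p^r)$ is injective. By the Serre spectral sequence, it suffices to prove the corresponding statement for $\Omega^\infty Q\to\{\Omega^\infty(Q/p^r)\}$.

Since $\tau_{\le0}Q$ is pro-isomorphic to $\{(\tau_{\le0}Q)/p^r\}$, a Postnikov induction reduces us to $Q=\Sigma^i\pi$, with $i\ge1$ and $\pi$ of finite type at $p$. Here $\Omega^\infty Q\to\Omega^\infty Q^\wedge_p$ is a mod $p$ homology isomorphism \cite[Chapter VI]{BK}. The spectrum $Q^\wedge_p$ is a finite sum of positive shifts of $\ZZ_p$ and of groups $\ZZ/p^s$. The statement now follows from $H^*K(\ZZ_p,j)=\colim_rH^*K(\ZZ/p^r,j)$.
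\end{proof}

\subsection{Completed $K$-Theory}
Theorem \ref{segal} allows only finitely many components. To handle infinitely many, we replace their sum by their product.

\begin{proposition}\label{completion}
Let $1\le m\le\infty$, and let $\cV$ be a small category with colimits indexed by $m$-truncated $p$-finite spaces. Assume the following.
\begin{itemize}
\item[(F)] Under coproduct, $\cV^\simeq=\Free(\coprod_{i\in I}X_i)$, where each $X_i$ is almost finite.
\item[(P)] Fix $i\in I$ and a finite $k$ with $1\le k\le m$. Up to isomorphism, only finitely many indecomposable $\cY\in\cV^{B^kC_p}$ have a colimit with a summand in $X_i$.
\end{itemize}
Then there is an object $\widehat K_\cV\in\CMon^{(p)}_m(\Sp^\wedge_p)$ and a map $K_\cV\to\widehat K_\cV$ whose value at $\pt$ is the canonical map
\[\Big(\bigoplus_i\Sph[X_i]\Big)^\wedge_p\longrightarrow\prod_i\Sph[X_i]^\wedge_p.\]
\end{proposition}
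\begin{proof}
Put $\cM=\cV^\simeq$. For a finite subset $S\subset I$, let $X_S=\coprod_{i\in S}X_i$, and let $\cM_S\subset\cM$ consist of the objects with no summand in $X_S$. Then $\cM=\cM_S\times\Free(X_S)$. For each $A$, the map $\{\cM_S^A\}_S\to\cM^A$ is a monomorphism of pro-objects in commutative monoids.

We claim that all spans preserve these subobjects. This is clear for restrictions. For $f\colon A\to B$, we must find for each $S$ an $S'$ with $f_!(\cM_{S'}^A)\subset\cM_S^B$. This property can be checked on the fibers of $f$, is stable under composition, and holds for finite coverings. So we may take $f\colon B^kC_p\to\pt$. By (P), finitely many indecomposable local systems have a colimit outside $\cM_S$. Let $S'$ index all the summands of their fibers. A local system with values in $\cM_{S'}$ has none of them as a summand, so its colimit lies in $\cM_S$.

The subobjects therefore form a subfunctor on spans, and we define
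\[\widehat K_\cV(A)=\operatorname{cofib}\Big(\lim_S\big((\cM_S^A)^\gp\big)^\wedge_p\longrightarrow\big((\cM^A)^\gp\big)^\wedge_p\Big).\]
Naturally with respect to restrictions, this is
\[\lim_S\big((\Free(X_S)^A)^\gp\big)^\wedge_p\simeq\lim_S\big(\Sph[X_S]^\wedge_p\big)^A,\]
by Theorem \ref{segal}. This proves the Segal condition and identifies the value at $\pt$.
\end{proof}

\section{Semiadditive Height at Least 2}
Fix $n\ge2$. We construct a symmetric monoidal category $\cV$ that satisfies (F) and (P) and has a Fourier transform of height $n$. There are three steps.
\begin{itemize}
\item We choose an ambient category $\cW$ whose unit has few automorphisms (\S\ref{sec:ambient}).
\item We show that colimits over $B^kC_p$, for $1\le k\le n-2$, preserve this property (\S\ref{sec:tame}).
\item We show that the objects obtained in this way are also closed under the remaining colimits (\S\ref{sec:closure}).
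\end{itemize}

\subsection{The Ambient Category}\label{sec:ambient}
For $n\ge3$ we use a form of separable closure, in the spirit of \cite{BSY}.

\begin{proposition}\label{ambient}
There is a nonzero $\infty$-semiadditive $\cW\in\CAlg(\PrL)$ with $(n-1)$-truncated mapping spaces, whose unit has an orientation $\omega$ of height $n-1$, and for which $U=\one^\times$ satisfies:
\begin{itemize}
\item[(a)] The group $(\pi_{n-1}U)[p]$ is generated by $\omega$.
\item[(b)] Each $\pi_iU$ has finite type at $p$.
\item[(c)] Every map of spaces $B^{n-1}C_p\to BU$ is null.
\end{itemize}
\end{proposition}
\begin{proof}
Let $\cE_d=\CMon_\infty(\Spc_{\le d})$. This category is $\infty$-semiadditive and has $d$-truncated mapping spaces. Its underlying space functor preserves filtered colimits, because $\pi$-finite limits of $d$-truncated spaces are computed on finite skeleta.

We first construct nonzero algebras $\cA_d\in\CAlg(\cE_d)$ oriented of height $d$. Let $\cA_1$ be the groupoid of finite-dimensional complex vector spaces. Given $\cA_d$, let $\cA_{d+1}$ be the core of the closure of the unit under $\pi$-finite colimits in $\Mod_{\cA_d}(\cE_d)$. These algebras are oriented by (S5), starting from the classical Fourier transform.

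If $n=2$, take $\cW=\Mod_{\cA_1}(\cE_1)$. Then $U=\Sigma\CC^\times$, with $\CC^\times$ discrete. Conditions (a) and (b) are clear, and (c) says that $H^2(C_p;\CC^\times)=0$.

Now let $n\ge3$, and let $\cA\in\CAlg(\cE_{n-1})$ be nonzero and oriented. A map of spectra $f\colon\Sigma^j\FF_p\to\Sigma\cA^\times$, with $0\le j\le n$, defines an invertible local system $\mathcal L_f$ of $\cA$-modules on $B^jC_p$. Its colimit is the Thom algebra
\[\cA_f=\cA\otimes_{\cA[\cA^\times]}\cA[\fib(f)],\]
over which $f$ becomes null. By Proposition \ref{fourier}, $\Phi\mathcal L_f\ne0$. If $j<n$, then $\Phi\mathcal L_f$ is a local system on a connected space with fiber $\cA_f$, so $\cA_f\ne0$. If $j=n$, then its fibers are the $\cA_{f+c\omega}$ for $c\in\FF_p$, so one of these is nonzero.

An algebra is nonzero exactly when $0\ne1$ in its set of components, and this persists under filtered colimits. The functors $\cA\mapsto[\Sigma^j\FF_p,\Sigma\cA^\times]$ preserve filtered colimits, since $\cA^\times$ is uniformly truncated. Starting from $\cA_{n-1}$, we therefore obtain by transfinite iteration a nonzero oriented algebra $\cA$ such that $U=\cA^\times$ satisfies
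\[[\Sigma^j\FF_p,\Sigma U]=0\quad(0\le j<n),\qquad[\Sigma^n\FF_p,\Sigma U]=\FF_p\cdot\omega.\]
Put $\cW=\Mod_\cA(\cE_{n-1})$. The second formula is (a).

For $i\ge0$, the spectrum $\tau_{\le n}(\Sigma^i\Sph/p)$ is a finite extension of spectra $\Sigma^j\FF_p$ with $0\le j\le n$. So $[\Sigma^i\Sph/p,\Sigma U]$ is finite. This group is an extension of $(\pi_{i-1}U)[p]$ by $(\pi_iU)/p$, which gives (b).

Finally, $\Sigma^\infty B^{n-1}C_p\to\Sigma^{n-1}\FF_p$ is an isomorphism on homotopy in degrees less than $2n-2$. As $n<2n-2$ and $\Sigma U$ is $n$-truncated, (c) follows from the case $j=n-1$ of the first formula.
\end{proof}

We fix such a $\cW$. Every component $B\Aut(Y)$ of $\cW^\simeq$ is $n$-truncated.

\subsection{Indecomposable Objects}\label{sec:tame}
For $Y\in\cW$ and a nonempty finite set $J$, let $D_J(Y)$ be the fiber of $\bigoplus\colon(\cW^\simeq)^J\to\cW^\simeq$ over $Y$. This is the space of decompositions of $Y$ indexed by $J$. It is covariant in $J$. An object is \emph{indecomposable} if it is nonzero and is not a sum of two nonzero objects; equivalently, $D_J(Y)=J$ for all $J$.

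\begin{lemma}\label{ks}
The spaces $D_J(Y)$ are discrete, and $\one$ is indecomposable. The finite sums of indecomposable objects are closed under summands, and their groupoid is the free commutative monoid on the groupoid of indecomposable objects.
\end{lemma}
\begin{proof}
For a finite $\FF_p$-vector space $V$ with dual $V^\vee$, Proposition \ref{fourier} gives
\[D_V(Y)\simeq\Map_*(B^nV^\vee,B\Aut(Y))\simeq\Hom(V^\vee,\pi_nB\Aut(Y)),\]
naturally in linear maps. By Proposition \ref{ambient}(a), $D_{\FF_p}(\one)$ has at most $p$ points, so $\one$ is indecomposable.

Since $n\ge2$, the group $\pi_nB\Aut(Y)$ is abelian. Hence $D_{I\times J}(Y)\to D_I(Y)\times D_J(Y)$ is a bijection of sets when $I$ and $J$ are vector spaces. Every nonempty finite set is a retract of a vector space, so this holds for all $I$ and $J$. Taking the fiber over a decomposition $Y=\bigoplus_{i\in I}Y_i$ gives $D_J(Y)=\prod_iD_J(Y_i)$.

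If the $Y_i$ are indecomposable, then $D_J(Y)=J^I$, so every decomposition is a regrouping of the given one in a unique way. The decompositions into indecomposables correspond to bijections $I\to J$. So the fiber over $Y$ of the map from the free monoid is contractible.
\end{proof}

\begin{defn}
An indecomposable object $Y$ is \emph{tame} if the map $BU\to B\Aut(Y)$, given by tensoring with $Y$, has $\pi$-finite fibers.
\end{defn}

The unit is tame. If $Y$ is tame, then the homotopy quotient of $B\Aut(Y)$ by the action of $BU$ is $\pi$-finite. So $B\Aut(Y)$ is almost finite, with $P=\Sigma U$.

\begin{proposition}\label{tame}
Let $1\le k\le n-2$, and let $\cY\in\cW^{B^kC_p}$ have tame fiber $Y$. Then $Z=\colim\cY$ is tame.
\end{proposition}
\begin{proof}
The local system $\Phi\cY$ is indecomposable and has fiber $Z$. Its base $F=B^{n-k}C_p$ is simply connected. As the spaces $D_J$ are discrete, every decomposition of the fiber extends over $F$. So $Z$ is indecomposable.

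By Remark \ref{pointed}, the map $B\Aut(\cY)\to B\Aut(Y)$ has $\pi$-finite fibers. Hence so does $BU\to B\Aut(\cY)$. Put $X=B\Aut(Z)$. Since $\Phi$ is a $\cW$-linear equivalence, the map
\[BU\longrightarrow B\Aut(\Phi\cY)=\Map(F,X)_{\Phi\cY}\]
also has $\pi$-finite fibers. The subscript denotes a connected component.

We prove by descending induction on $i\ge1$ that $\pi_iBU\to\pi_iX$ has finite kernel and cokernel. This is trivial for $i>n$. Assume it in degrees $j>i$. Then the groups $\pi_jX$ with $j>i$ have finite type at $p$. By obstruction theory, $\pi_l\Map_*(F,X)$ is built from subquotients of the groups $\widetilde H^s(F;\pi_{l+s}X)$, and only $s\ge2$ contributes. It is therefore finite for $l\ge i-1$, including when $l=0$. The fiber sequence
\[\Map_*(F,X)\longrightarrow\Map(F,X)\longrightarrow X\]
now shows that $\pi_i\Map(F,X)_{\Phi\cY}\to\pi_iX$ has finite kernel and cokernel. This completes the induction.
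\end{proof}

\subsection{Closure under Colimits}\label{sec:closure}
Let $\cI_0=\{\one\}$. Let $\cI_{r+1}$ consist of $\cI_r$ together with the colimits of all local systems on $B^kC_p$, for $1\le k\le n-2$, whose fiber is in $\cI_r$. Put $\cI=\bigcup_r\cI_r$. Let $\cV\subset\cW$ be the full subcategory of finite sums of objects of $\cI$.

All objects of $\cI$ are tame by Proposition \ref{tame}. The tensor product preserves colimits, so $\cI$ and $\cV$ are closed under it. By Lemma \ref{ks} and \eqref{covers}, a $\cV$-valued local system on $B^kC_p$ is a finite sum of two kinds of local systems: those with fiber in $\cI$ and, if $k=1$, those induced from an object of $\cI$. Hence $\cV$ is closed under colimits over $B^kC_p$ for $1\le k\le n-2$.

The case $k=n-1$ is the essential one. Its proof is a version of the Stone--von Neumann theorem.

\begin{proposition}\label{closure}
The category $\cV$ is closed under colimits indexed by $n$-truncated $p$-finite spaces.
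\end{proposition}
\begin{proof}
It remains to treat local systems $\cZ$ on $B^nC_p$ or on $B^{n-1}C_p$ with fiber $Z\in\cI$. On $B^nC_p$, the object $Z$ is the direct sum of the $p$ fibers of $\Phi\cZ$. One of these fibers is $\colim\cZ$, which is therefore $0$ or $Z$.

Put $D=B^{n-1}C_p$. We show by induction on $r$ that $\colim_D\cZ\in\cV$ if $Z\in\cI_r$. If $Z=\one$, then $\cZ$ is constant by Proposition \ref{ambient}(c). Its colimit is $\one[D]\simeq\one^{\oplus p}$, by the orientation of $\one$. This finishes the proof when $n=2$.

Let $n\ge3$, and suppose that $Z=\colim_{B^kC_p}\cY$, where $1\le k\le n-2$ and $\cY$ has fiber $Y\in\cI_{r-1}$. Put $F=B^{n-k}C_p$. The local systems $\Phi\cY$ and $\cZ$ have the same fiber. They define a map $F\vee D\to B\Aut(Z)$, which factors through $H=\tau_{\le n}(F\vee D)$. Let $\cX$ be the resulting local system on $H$.

We describe $H$ using a family of $\FF_p$-modules $N_d$ indexed by $d\in D$.
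\begin{itemize}
\item If $k<n-2$, then $H=F\times D$. Let $N_d=\Sigma^k\FF_p$ be constant.
\item If $k=n-2$, then $F=B^2C_p$, and $\pi_n(F\vee D)\cong C_p$ is generated by the Whitehead product. So $H$ is the fiber of the cup product $F\times D\to B^{n+1}C_p$. Identify $D$ with $\Map_{\FF_p}(\FF_p,\Sigma^{n-1}\FF_p)$, and let $N_d=\fib(d)$. Then $N_d^*$ is the fiber of $\pm d\colon\Sigma^2\FF_p\to\Sigma^{n+1}\FF_p$.
\end{itemize}
In both cases $H$ is the total space of the family $\underline N_d^*$. The map $D\to H$ is the zero section. The map $F\to\underline N_0^*$ is dual to the projection $N_0\to\Sigma^k\FF_p$.

Let $H'$ be the total space of the family $\underline N_d$. In the first case $H'=B^kC_p\times D$. In the second case it is the fiber of the multiplication $\FF_p\times D\to D$, so
\[H'\simeq(B^kC_p\times D)\sqcup\coprod_{\FF_p^\times}\pt.\]
Applying Proposition \ref{fourier} over each point of $D$ gives an equivalence $\cW^{H'}\simeq\cW^H$. Let $\cX'$ correspond to $\cX$. By naturality for $N_d\to0$, the left Kan extension of $\cX'$ along $H'\to D$ is $\cX|_D=\cZ$. Hence
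\[\colim_D\cZ\simeq\colim_{H'}\cX'.\]
By naturality for $N_0\to\Sigma^k\FF_p$, the left Kan extension of $\cX'|_{\underline N_0}$ to $B^kC_p$ is $\cY$. The map $\underline N_0\to B^kC_p$ is a finite covering, and $\underline N_0$ meets every component of $H'$. So every fiber of $\cX'$ is a summand of $Y$, and is therefore $0$ or $Y$.

The isolated points of $H'$ thus contribute objects of $\cV$. On $B^kC_p\times D$ we take the colimit over $D$ first. It lies in $\cV$ by the inductive hypothesis for $Y$. The remaining colimit is over $B^kC_p$ with $k\le n-2$, so it also lies in $\cV$.
\end{proof}

\subsection{Proofs of the Main Theorems}\label{sec:mainproof}
\begin{proof}[Proof of Theorem \ref{C}]
We check the hypotheses of Proposition \ref{completion} for $\cV$, with $m=n$. Condition (F) follows from Lemma \ref{ks} and Proposition \ref{tame}. For (P), fix $Z\in\cI$, and let $\cY$ be an indecomposable local system on $B^kC_p$ whose colimit has $Z$ as a summand. By (S5), $\Phi\cY$ is an indecomposable $\cV$-valued local system on $B^{n-k}C_p$, and $Z$ is a summand of one of its fibers. By \eqref{covers} and Remark \ref{pointed}, there are only finitely many such local systems. Hence there are only finitely many $\cY$.

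Let $R$ be the localization of $K_\cV$ in $\CMon^{(p)}_n(\Sp^\wedge_p)$. It is a commutative algebra by (S1) and (S2). Let $\cC$ be its category of modules, which is stable, $p$-complete and $n$-semiadditive. There is a map $\cV^\simeq\to\underline R$ of commutative algebras in $\CMon_n^{(p)}(\Spc)$.

In $\cV$ we have $\one[B^{n-1}C_p]\simeq\one^{\oplus p}$. We also have $\one[B^nC_p]\simeq\one$, because mapping spaces are $(n-1)$-truncated. So $|B^{n-1}C_p|=p$ and $|B^nC_p|=1$ in $\cC$. Thus $\cC$ has height $n$, and it is $\infty$-semiadditive by (S3). Its unit is oriented by (S5) and Lemma \ref{kernel}.

Since $\widehat K_\cV$ satisfies the Segal condition, the map $K_\cV\to\widehat K_\cV$ factors through $R$. The composite
\[\Sph_p\longrightarrow R(\pt)\longrightarrow\widehat K_\cV(\pt)=\prod_{Y\in\cI/\simeq}\Sph[B\Aut(Y)]^\wedge_p\longrightarrow\Sph[BU]^\wedge_p\longrightarrow\Sph_p\]
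is the identity, and $R(\pt)=\End(\one_\cC)$.

If $n=2$, then $\cI=\{\one\}$ and $K_\cV=\widehat K_\cV=R$. Hence $R(\pt)=\Sph[B^2\CC^\times]^\wedge_p\simeq\Sph[K(\ZZ,3)]^\wedge_p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
For $n=0$ we have $\tsadi_0=\Sp_{\mathbb Q}$ \cite[Example 5.3.7]{CSY21}, which is already virtually orientable.

For $n=1$, the category $\widehat\tsadi_1$ is $T(1)$-local by Proposition \ref{heightone}. So it receives a map from $\Sp_{T(1)}$ in $\CAlg(\PrL)$. By the universal properties of the two categories, this map is inverse to $\widehat\tsadi_1\to\Sp_{T(1)}$.

For $n\ge2$, the category $\cC$ of Theorem \ref{C} receives a map from $\widehat\tsadi_n$. So $\Sph_p$ is a retract of the endomorphism spectrum of the unit of $\widehat\tsadi_n$. That spectrum is therefore not $T(n)$-local.
\end{proof}

\begin{rem}
The proof shows more for $n\ge2$: no nonzero finite $p$-local spectrum annihilates $\widehat\tsadi_n$. The construction has no analogue in height $1$. There the group $\pi_1B\Aut(Y)$ in Lemma \ref{ks} need not be abelian, and indeed the monoid of vector spaces is not free.
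\end{rem}

\subsection{Unbounded Semiadditivity}\label{sec:unbounded}
\begin{proof}[Proof of Corollary \ref{E}]
For $1\le m\le\infty$, let $\cF_m$ be the category of $m$-truncated $p$-finite spaces. It has all $p$-finite colimits, computed by truncating total spaces. Its core is free on the connected objects, whose automorphism spaces are $\pi$-finite. So (F) holds.

To check (P), consider an indecomposable local system on $B^kC_p$ with colimit $Z$ and fiber $Y$. The long exact sequence shows that $Y$ has at most $p$ components and that $|\pi_iY|\le p\,|\pi_iZ|$. It also shows that $\pi_iY=0$ whenever $\pi_iZ=0$ and $i\ne k-1$. So there are finitely many possible $Y$, and each is the fiber of finitely many local systems. Thus $\widehat K_{\cF_m}$ is defined on spans of all $p$-finite spaces.

Let $m<\infty$. The inclusion $\cF_m\subset\cF_{m+1}$ preserves colimits indexed by $m$-truncated $p$-finite spaces, and it respects the subobjects in the proof of Proposition \ref{completion}. It induces a map
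\[\widehat K_{\cF_m}\longrightarrow\widehat K_{\cF_{m+1}}\qquad\text{in }\CMon^{(p)}_m(\Sp_{(p)})\]
that sends $[\pt]$ to $[\pt]$. The operator $|B^{m+1}C_p|$ fixes $[\pt]$ in the source. In the target it sends $[\pt]$ to $[B^{m+1}C_p]\ne[\pt]$. So this map does not lift to $(m+1)$-commutative monoids, and the forgetful functor $\CMon^{(p)}_{m+1}(\Sp_{(p)})\to\CMon^{(p)}_m(\Sp_{(p)})$ is not an equivalence. By (S1) and (S3), the category $\CMon^{(p)}_m(\Sp_{(p)})$ is $m$-semiadditive but not $(m+1)$-semiadditive.

Finally, consider the nonzero $p$-complete object $\widehat K_{\cF_\infty}$ of $\CMon^{(p)}_\infty(\Sp_{(p)})$. Its underlying spectrum is $\lim_c\Sph[X_{S_c}]^\wedge_p$, where $S_c$ is the finite set of connected $c$-truncated $p$-finite spaces whose homotopy groups have order at most $c$. For $k\ge1$, the operator $|B^kC_p|$ is induced by $Z\mapsto Z\times B^kC_p$. This preserves the complement of $S_c$, so it acts on the tower, and it acts nilpotently on each stage. The inverse limit of $\widehat K_{\cF_\infty}$ along $|B^kC_p|$ therefore vanishes. Hence $\widehat K_{\cF_\infty}$ is complete with respect to every $|B^kC_p|$, that is, it has infinite height.
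\end{proof}

\end{document}
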